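\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\del}{\partial}
\newcommand{\Bs}{{\rm Bs}}
\newcommand{\Ram}{{\rm Ram}}

\begin{document}
\title[Linear systems on general abelian varieties]{The Bohr-Sommerfeld fibers and the linear systems on general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14K25, 14C20, 53D50}
\maketitle

\begin{abstract}
Let $(X,L)$ be a general polarized complex abelian variety of dimension $g$ and of an arbitrary type $(d_1,\ldots,d_g)$. We show that $|L|$ is base point free if and only if $d_1\cdots d_g\ge g+1$ and $(d_1,d_g)\neq(1,2)$, and that it is birational onto its image if and only if $d_1\cdots d_g\ge g+2$ and $d_g\ge 3$. We also determine the dimension of the base locus for every type. For the proof we fix the symplectic torus and move its complex structure so that the theta functions localize at the Bohr-Sommerfeld fibers. The limit depends on the fiber from which it is observed, and a topological argument allows us to choose this fiber.
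\end{abstract}

\section{Introduction}
In this article we apply the localization of holomorphic sections at the Bohr-Sommerfeld fibers to a classical problem on abelian varieties. An ample line bundle $L$ on a complex abelian variety $X$ of dimension $g$ has a type $(d_1,\ldots,d_g)$, where $d_1|\cdots|d_g$, and
\begin{align*}
\chi:=\dim H^0(X,L)=d_1\cdots d_g.
\end{align*}
Denote by $\phi_L\colon X\dashrightarrow\bP^{\chi-1}$ the map given by $|L|$. By the theorem of Lefschetz, $L$ is base point free if $d_1\ge 2$ and very ample if $d_1\ge 3$, and Ohbuchi \cite{Ohbuchi} decided when it is very ample for $d_1=2$. If $d_1=1$ these theorems do not apply. The problem is to determine the types for which $\phi_L$ is a morphism, or is birational onto its image, when $(X,L)$ is general in its moduli space.

The surfaces are treated in \cite[Chapter 10]{BL}, and the threefolds were studied by Birkenhake, Lange and Ramanan \cite{BLR}. The closest earlier work is that of Debarre, Hulek and Spandaw \cite{DHS} on the types $(1,\ldots,1,d)$. They showed that a general $L$ of this type is base point free if and only if $d\ge g+1$, that the base locus has dimension $g-d$ for smaller $d$, and that $\phi_L$ is birational if and only if $d\ge g+2$. They also pointed out that the answer does not depend on $\chi$ alone, since the type $(1,2,2)$ always has base points; see Nagaraj and Ramanan \cite{NR}.

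For an arbitrary type, sufficient conditions follow from the results on projective normality and on the basepoint-freeness threshold by Iyer \cite{Iyer}, by Hwang and To \cite{HT}, by Jiang \cite{Jiang} and by Ito \cite{Ito}. These require $\chi$ to grow at least exponentially with $g$. One can also take products of the examples in \cite{DHS}, which gives base point freeness when $\sum_i(d_i-1)\ge g$. For the type $(1,\ldots,1,3,\ldots,3)$ with $b$ entries equal to $3$, all of these criteria need $g$ to be bounded by a constant multiple of $b$. We will see that the exact range is $g\le 3^b-1$.

Now we state the main results. In all of them $(X,L)$ is a general polarized abelian variety of dimension $g\ge 1$ and type $(d_1,\ldots,d_g)$.

\begin{thm}\label{main1}
$|L|$ is base point free if and only if $\chi\ge g+1$ and $(d_1,d_g)\neq(1,2)$.
\end{thm}

\begin{thm}\label{main2}
$\phi_L$ is birational onto its image if and only if $\chi\ge g+2$ and $d_g\ge 3$. In this case $\phi_L$ is a finite morphism, unramified outside a subset of codimension at least two.
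\end{thm}

\begin{thm}\label{main3}
If $\chi\le g$, then the base locus of $|L|$ has pure dimension $g-\chi$. If $\chi>g$ and $(d_1,d_g)=(1,2)$, then it is finite and nonempty.
\end{thm}

Thus the obvious numerical conditions are sufficient, except for the types whose entries are all $1$ or $2$. We do not treat very ampleness in this article.

Our approach comes from the geometric quantization. Hattori \cite{Hattori} fixes a symplectic manifold with a prequantum line bundle and a Lagrangian fibration, and lets the compatible complex structures converge to the real polarization. He then takes the \emph{pointed} limit of the frame bundle. The limit depends on the position of the base point relative to the Bohr-Sommerfeld fibers, and a Bohr-Sommerfeld fiber carries exactly one ground state, which is a Gaussian. For theta functions the localization at these fibers was shown by Baier, Mour\~ao and Nunes \cite{BMN}. On a torus the sections are explicit, so we compute their pointed limits directly and do not need the measured Gromov-Hausdorff convergence itself.

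We use the idea twice. Between two adjacent Bohr-Sommerfeld fibers only two Gaussians survive, and this shows that birationality in dimension $g$ implies base point freeness in dimension $g+1$. This step is a rank one degeneration in the sense of Mumford \cite{Mumford}, and degenerations of this kind were also used in \cite{DHS}. Next, by the purity of the branch locus, birationality follows if $\phi_L$ has no ramification divisor. Such a divisor would have to meet every fiber of the projection to the degenerating directions, because the underlying manifold and $c_1(L)$ are fixed. Hence it suffices to examine one pointed limit, and we may choose one in which each theta function keeps a single Gaussian. In that limit the group structure of $\bigoplus_i\Z/d_i\Z$ plays no role, which is why all types can be treated at once.

This article is organized as follows. In Section \ref{sec theta} we describe the theta functions as sections of a fixed prequantum line bundle. In Section \ref{sec top} we give the topological estimate of dimensions. In Section \ref{sec conv} we compute the pointed limits, and in Section \ref{sec ram} we study the ramification of the limit map. We prove the main results for $d_g\ge 3$ in Section \ref{sec bir}, and for the remaining types in Section \ref{sec two}.

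\section{Theta functions and Bohr-Sommerfeld fibers}\label{sec theta}
Put $\ee(t):=e^{2\pi\sqrt{-1}t}$ and $v\cdot z:=\sum_iv_iz_i$. Let $D={\rm diag}(d_1,\ldots,d_g)$ be a type. We permute its entries freely when it is convenient, which amounts to permuting the coordinates. Define
\begin{align*}
X:=(\R^g/D\Z^g)\times(\R^g/\Z^g),\quad
\omega:=2\pi\sum_i dx_i\wedge du_i,\quad \mu(x,u):=x.
\end{align*}
Let $L$ be the line bundle whose sections are the functions with $\psi(x+l,u+k)=\ee(l\cdot u)\psi(x,u)$ for $l\in D\Z^g$ and $k\in\Z^g$. The connection $\nabla:=d-2\pi\sqrt{-1}\sum_ix_idu_i$ has curvature $-\sqrt{-1}\omega$. Along $\mu^{-1}(x)$ its parallel sections are locally the multiples of $\ee(x\cdot u)$. Hence the Bohr-Sommerfeld fibers are the $\chi$ fibers over $\Z^g/D\Z^g$.

Let $\mathfrak{H}_g$ be the Siegel upper half space. For $\Omega\in\mathfrak{H}_g$, the coordinate $z:=u-\Omega x$ defines an $\omega$-compatible complex structure on $X$. We obtain the abelian variety
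\begin{align*}
X_\Omega=\C^g/(\Z^g+\Omega D\Z^g),
\end{align*}
on which $L$ is an ample line bundle of type $D$. For $c\in\Z^g/D\Z^g$ put
\begin{align*}
\theta_c(z;\Omega):=\sum_{v\in c}\ee\left(\tfrac12 v\cdot\Omega v+v\cdot z\right).
\end{align*}
Then the sections
\begin{align*}
\ee\left(\tfrac12x\cdot\Omega x\right)\theta_c(z;\Omega)
=\sum_{v\in c}\ee\left(\tfrac12(v-x)\cdot\Omega(v-x)+v\cdot u\right)
\end{align*}
form a basis of $H^0(X_\Omega,L)$, and each of them is a Gaussian centered at one Bohr-Sommerfeld fiber. Up to translation, every ample line bundle of type $D$ arises in this way \cite[Chapters 3 and 8]{BL}.

Write $\Theta:=(\theta_c)_c\colon\C^g\to\C^\chi$, and define the subsets of $X_\Omega$ by
\begin{align*}
\Bs_\Omega:=\{\Theta=0\},\quad
\Ram_\Omega:=\{{\rm rank}(\Theta,\del_1\Theta,\ldots,\del_g\Theta)\le g\}.
\end{align*}
The complement of $\Ram_\Omega$ is the set where $\phi_L$ is defined and is an immersion. The unions of these sets over all $\Omega$ are closed in $X\times\mathfrak{H}_g$. We give the empty set the dimension $-1$.

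The word {\it general} refers to a nonempty Zariski open subset of the moduli space, which is irreducible. We use the following known facts.
\begin{itemize}
\item[(F1)] An upper bound for $\dim\Bs_\Omega$ or $\dim\Ram_\Omega$ is a Zariski open condition, by the semicontinuity of the fiber dimension. So is the condition that $\phi_L$ is a morphism birational onto its image \cite[Proposition 5]{DHS}. Hence it suffices to verify these conditions for one $\Omega$.
\item[(F2)] If $\Omega$ lies outside a countable union of proper analytic subsets, then ${\rm End}(X_\Omega)=\Z$ and every Hodge class in $H^{2k}(X_\Omega,\Q)$ is a multiple of $c_1(L)^k$; see \cite{Mattuck} and \cite[Chapter 17]{BL}. We call such $\Omega$ {\it very general}.
\item[(F3)] The group $K(L)$ of the points $\kappa$ with $t_\kappa^*L\cong L$ is isomorphic to $(\Z^g/D\Z^g)^2$. It acts faithfully on $\bP^{\chi-1}$, and $\phi_L$ is equivariant \cite[Chapter 6]{BL}.
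\end{itemize}

\section{Topology}\label{sec top}
The next lemma reduces a statement on the whole of $X$ to a statement on one cycle.

\begin{lem}\label{cycle}
Let $A_\Omega$ stand for either $\Bs_\Omega$ or $\Ram_\Omega$. Let $W$ be a compact oriented manifold of dimension $2k$, and let $f\colon W\to X$ be a continuous map with $\int_Wf^*c_1(L)^k\neq0$. If $f(W)\cap A_{\Omega_0}=\emptyset$ for some $\Omega_0$, then $\dim A_\Omega<g-k$ for general $\Omega$.
\end{lem}
\begin{proof}
Since $f(W)$ is compact, it is disjoint from $A_\Omega$ for all $\Omega$ near $\Omega_0$. Take such an $\Omega$ which is very general. If $\dim A_\Omega\ge g-k$, then $A_\Omega$ contains a subvariety $Z$ of codimension $k$. By (F2) we have $[Z]=\lambda c_1(L)^k$, and $\lambda>0$ because $L$ is ample. On the other hand $[Z]$ vanishes on $X\setminus Z$, hence $f^*[Z]=0$. This contradicts the assumption. Therefore $\dim A_\Omega<g-k$, and (F1) gives the assertion.
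\end{proof}

\section{Convergence}\label{sec conv}
\subsection{The family of complex structures}
Let $g=m+n$ with $m,n\ge1$ and $D=D'\oplus D''$, and write $x=(x',x'')$ and $u=(u',u'')$ accordingly. We denote the objects belonging to $D''$ by $X'',L'',\Theta''$. Fix $\Omega''\in\mathfrak{H}_n$ and a complex $n\times m$ matrix $a$. For small $s>0$ we have
\begin{align*}
\Omega_s:=
\begin{pmatrix}
\sqrt{-1}s^{-1}I_m&{}^ta\\ a&\Omega''
\end{pmatrix}\in\mathfrak{H}_g.
\end{align*}
As $s\to0$, the K\"ahler polarizations converge to a polarization which is real in the directions of $u'$. This is the family of \cite{Hattori} applied to $m$ of the $g$ directions.

The holomorphic coordinates of the point $(x,u)$ are $(w-\sqrt{-1}s^{-1}x',z)$, where
\begin{align}
w:=u'-{}^tax'',\quad z:=u''-ax'-\Omega''x''.\label{coord}
\end{align}
Note that $w$ and $z$ do not depend on $s$. For $c'\in\Z^m/D'\Z^m$, denote by $\Theta_{c'}$ the block of $\Theta$ with the indices $(c',c'')$, where $c''$ varies. Summing first over the last $n$ variables, we obtain
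\begin{align}
&e^{-\pi\|x'\|^2/s}\,\Theta_{c'}(w-\sqrt{-1}s^{-1}x',z;\Omega_s)\notag\\
&\qquad=\sum_{v\in c'}e^{-\pi\|v-x'\|^2/s}\,\ee(v\cdot w)\,\Theta''(z+av).\label{expansion}
\end{align}
This holds for all $(w,z)\in\C^g$ and $x'\in\R^m$. If $(w,z)$ stays in a compact set, then the quasi-periodicity of $\Theta''$ gives a constant $C$ with
\begin{align}
\|\ee(v\cdot w)\Theta''(z+av)\|\le Ce^{C\|v\|^2}\quad(v\in\Z^m).\label{growth}
\end{align}

\subsection{The limit between two Bohr-Sommerfeld fibers}
\begin{prop}\label{step up}
Suppose that for some $\Omega''$ the map $\phi_{L''}$ is a morphism birational onto its image. Then a general polarization of type $(1)\oplus D''$ is base point free.
\end{prop}
\begin{proof}
Since $L''$ is ample, $\phi_{L''}$ is finite. Being birational, it is injective over a dense open subset of its image. Hence the pairs $p\neq q$ with $\phi_{L''}(p)=\phi_{L''}(q)$ form a set of dimension less than $n$. So we can take $a\in\C^n$ whose class is neither $0$ nor of the form $q-p$ for such a pair. Then $\Theta''(z)$ and $\Theta''(z+a)$ are linearly independent for every $z$.

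Now put $m=1$ and $D'=(1)$. Every point of $X$ has a representative with $0\le x'\le1$ such that $(w,z)$ lies in a fixed compact set. On this set there is $\varepsilon>0$ with
\begin{align*}
\|\lambda_0\Theta''(z)+\lambda_1\ee(w)\Theta''(z+a)\|\ge\varepsilon\max\{|\lambda_0|,|\lambda_1|\}
\quad(\lambda_0,\lambda_1\in\C).
\end{align*}
Therefore the sum of the terms $v=0,1$ in \eqref{expansion} has norm at least $\varepsilon e^{-\pi/(4s)}$. The other terms have $|v-x'|\ge1$, and by \eqref{growth} their sum is $\mathcal{O}(e^{-\pi/(2s)})$ uniformly. Thus $\Bs_{\Omega_s}=\emptyset$ for small $s$.
\end{proof}

\subsection{The limit at a fixed fiber}
Let $D'={\rm diag}(d_1',\ldots,d_m')$, and put
\begin{align*}
y:=\tfrac12(d_1'-1,\ldots,d_m'-1),\quad
S:=\prod_{i=1}^m\{0,1,\ldots,d_i'-1\}.
\end{align*}
Every class $c'$ contains exactly one element $v(c')$ of the box $S$, and it is the unique element of $c'$ nearest to $y$. Hence there is $\delta>0$ with
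\begin{align*}
\|v-y\|^2-\|v(c')-y\|^2\ge\delta(1+\|v\|^2)\quad(v\in c',\ v\neq v(c')).
\end{align*}
Put $x'=y$ in \eqref{expansion} and multiply it by $e^{\pi\|v(c')-y\|^2/s}$. By \eqref{growth}, only the term $v(c')$ remains as $s\to0$. Consequently, after multiplying its components by positive constants depending on $s$, the map $\Theta(w-\sqrt{-1}s^{-1}y,z;\Omega_s)$ converges to
\begin{align}
F(w,z):=\big(\ee(v\cdot w)\,\Theta''(z+av)\big)_{v\in S}\label{limit}
\end{align}
locally uniformly on $\C^g$. Since the maps are holomorphic, their derivatives also converge.

\begin{prop}\label{fixed fiber}
Let $W\subset X''_{\Omega''}$ be a compact complex submanifold of dimension $k$, and let $\tilde{W}\subset\C^n$ be its inverse image.
\begin{itemize}
\item[(i)] If $F$ has no zero on $\C^m\times\tilde{W}$, then $\dim\Bs_\Omega<g-k$ for general $\Omega\in\mathfrak{H}_g$.
\item[(ii)] If $(F,\del_1F,\ldots,\del_gF)$ has rank $g+1$ on $\C^m\times\tilde{W}$, then $\dim\Ram_\Omega<g-k$ for general $\Omega\in\mathfrak{H}_g$.
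\end{itemize}
\end{prop}
\begin{proof}
Embed $X''$ in $X$ by $\iota(x'',u''):=((y,x''),(0,u''))$, and put $f(p):=\iota(p+ay)$ for $p\in W$. Since $\iota^*c_1(L)=c_1(L'')$, we have $\int_Wf^*c_1(L)^k>0$. By \eqref{coord}, the points of $f(W)$ have representatives with $x'=y$ whose coordinates $(w,z)$ lie in a compact subset of $\C^m\times\tilde{W}$ independent of $s$. Multiplying the components of $\Theta$ by nonzero constants changes neither its zeros nor the rank in (ii). Hence the above convergence shows that, for small $s$, $f(W)$ is disjoint from $\Bs_{\Omega_s}$ in case (i) and from $\Ram_{\Omega_s}$ in case (ii). Now we apply Lemma \ref{cycle}.
\end{proof}

\section{The ramification of the limit map}\label{sec ram}
The aim of this section is the following.

\begin{prop}\label{no divisor}
If $d_g\ge3$ and $\chi\ge g+2$, then $\dim\Ram_\Omega\le g-2$ for general $\Omega$.
\end{prop}

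Let $n$ be the number of entries of $D$ equal to $1$. If $n=0$, take a diagonal $\Omega$. Then $X_\Omega=E_1\times\cdots\times E_g$, and $\phi_L$ is the Segre product of the morphisms of degrees $d_i\ge2$ on the elliptic curves $E_i$. The last one is an embedding, so $\phi_L$ is an immersion along $\{p\}\times E_g$ for general $p$. Lemma \ref{cycle} with $k=1$ gives the assertion.

From now on we suppose $n\ge1$. Let $D'$ consist of the $m=g-n$ entries larger than $1$, so that $d_m'\ge3$ and $\#S=\chi\ge4$. Put
\begin{align*}
D'':=I_n,\quad\Omega'':=\sqrt{-1}I_n,\quad\Lambda:=\Z+\sqrt{-1}\Z,\quad E:=\C/\Lambda.
\end{align*}
Let $\mathcal{A}\subset\C^S$ be the space of the restrictions of affine functions, and put $N:=\C^S/\mathcal{A}$. We have
\begin{align}
\dim N=\chi-m-1\ge n+1.\label{dimN}
\end{align}
Denote by $\delta_v\in N$ the class of the characteristic function of $v\in S$. It is nonzero, since $v$ belongs to a collinear triple in $S$.

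\subsection{Elliptic curves in $\bP(N)$}
Let $\wp$ and $\zeta$ be the Weierstrass functions of $\Lambda$. We call $\alpha\in\C^m$ {\it irrational} if $\alpha\cdot v\notin\Lambda$ for all $v\in\Z^m\setminus\{0\}$. Such vectors are dense. For irrational $\alpha$, define
\begin{align*}
f_\alpha(t):=\big[\,v\mapsto\zeta(t+\alpha\cdot v)\,\big]\in N.
\end{align*}
Since the quasi-periods of $\zeta$ are constants, $f_\alpha$ is a meromorphic map from $E$ to $N$. Its poles are the distinct points $-\alpha\cdot v$ for $v\in S$. They are simple, with residues $\delta_v$.

\begin{lem}\label{nonzero}
$f_\alpha$ has no zero.
\end{lem}
\begin{proof}
Suppose $f_\alpha(t)=0$, so that $\zeta(t+\alpha\cdot v)$ is affine in $v\in S$. Let $v\in S$ satisfy $0<v_m<d_m'-1$, and put $t':=t+\alpha\cdot v$. The second difference in the last variable vanishes, hence the addition formula for $\zeta$ gives
\begin{align*}
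0=\zeta(t'+\alpha_m)+\zeta(t'-\alpha_m)-2\zeta(t')=\frac{\wp'(t')}{\wp(t')-\wp(\alpha_m)}.
\end{align*}
Therefore $2(t+\alpha\cdot v)\in\Lambda$. There are $\chi(d_m'-2)/d_m'\ge\chi/3>1$ such points $v$. For two of them we get $\alpha\cdot2(v-v')\in\Lambda$, which is a contradiction.
\end{proof}

Thus $f_\alpha$ defines a morphism $E\to\bP(N)$. Its image $C_\alpha$ consists of the points $[f_\alpha(t)]$, where $t$ is not a pole, and the points $[\delta_v]$. It is a curve spanning $\bP(N)$, because the $\delta_v$ span $N$.

\begin{lem}\label{avoid}
Let $\alpha$ be irrational, and let $P\subset N$ be a subspace of codimension at least $3$ with $\bP(P)\cap C_\alpha=\emptyset$. Then there are an irrational $\beta$ and a point $t$, not a pole of $f_\beta$, such that $f_\beta(t)\notin P$ and $\bP(P+\C f_\beta(t))\cap C_\alpha=\emptyset$.
\end{lem}
\begin{proof}
We work in $N/P$. Let $\bar{C}\subset\bP(N/P)$ be the projection of $C_\alpha$, which is a projective curve through $[\delta_0]$. It suffices to find $\beta$ and $t$ such that $f_\beta(t)$ is outside the affine cone over $\bar{C}$. Suppose that there are none. Near $t=0$ we have
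\begin{align*}
tf_\beta(t)=\delta_0+t\,h(\beta)+\mathcal{O}(t^2),\quad
h(\beta):=\sum_{v\in S\setminus\{0\}}\zeta(\beta\cdot v)\,\delta_v,
\end{align*}
and this defines a holomorphic arc in $\bar{C}$. Hence $h(\beta)$ lies in one of the finitely many planes of $N/P$ corresponding to the tangent lines of the branches of $\bar{C}$ at $[\delta_0]$. This holds for a dense set of $\beta$, and $h$ is meromorphic on $\C^m$. Therefore all values of $h$ lie in a single plane containing $\delta_0$.

On the other hand, the functions $\beta\mapsto\zeta(\beta\cdot v)$ for $v\in S\setminus\{0\}$ are linearly independent. Indeed, take $\beta_0\in\R_{>0}^m$ such that the numbers $\beta_0\cdot v$ are distinct. On the ray $\{\lambda\beta_0;\,\lambda>0\}$ the first poles $\lambda=1/(\beta_0\cdot v)$ of these functions are distinct. So the values of $h$ together with $\delta_0$ span $N/P$. This contradicts $\dim N/P\ge3$.
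\end{proof}

\subsection{The proof of Proposition \ref{no divisor}}
Fix an irrational $a_n\in\C^m$. Starting from $P=0$, we apply Lemma \ref{avoid} $n-1$ times with $\alpha=a_n$. This is possible by \eqref{dimN}. We obtain irrational vectors $a_1,\ldots,a_{n-1}$ and points $t_1,\ldots,t_{n-1}$, where $t_j$ is not a pole of $f_{a_j}$, such that
\begin{align}
f_{a_1}(t_1),\ldots,f_{a_{n-1}}(t_{n-1}),\xi\ \mbox{ are independent for all }[\xi]\in C_{a_n}.\label{indep}
\end{align}
Let $a$ be the matrix with rows $a_1,\ldots,a_n$.

Let $\vartheta$ be the Riemann theta function of $E$, and put $\sigma(t):=\vartheta(t+\frac{1+\sqrt{-1}}2)$. It has simple zeros exactly at $\Lambda$, and $\sigma'/\sigma-\zeta$ is an affine function. In the coordinates $t_j=z_j-\frac{1+\sqrt{-1}}2$, the limit map \eqref{limit} is given by
\begin{align*}
F_v=\ee(v\cdot w)\prod_{j=1}^n\sigma(t_j+a_j\cdot v)\quad(v\in S).
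\end{align*}
Let $W\cong E$ be the curve in $X''=E^n$ on which $t_1,\ldots,t_{n-1}$ take the above values and $t_n$ is arbitrary. We compute the rank of the $\chi\times(g+1)$ matrix $(F,\del_wF,\del_tF)$ over $W$. If $F_v\neq0$, then its $v$-th row divided by $F_v$ is
\begin{align}
\big(1,\ 2\pi\sqrt{-1}\,v,\ (\sigma'/\sigma)(t_1+a_1\cdot v),\ldots,(\sigma'/\sigma)(t_n+a_n\cdot v)\big).\label{row}
\end{align}

Suppose that $t_n$ is not a pole of $f_{a_n}$. Then $F_v\neq0$ for all $v$. The first $m+1$ columns of \eqref{row} form a basis of $\mathcal{A}$, and the others represent $f_{a_1}(t_1),\ldots,f_{a_n}(t_n)$. By \eqref{indep} the rank is $g+1$.

Suppose next that $t_n\equiv-a_n\cdot v_0$ for some $v_0\in S$. Then the last entry of the row $v_0$ is nonzero and its other entries vanish, while $F_v\neq0$ for $v\neq v_0$. So the rank is $g+1$ if the first $g$ columns of \eqref{row} are independent on $S\setminus\{v_0\}$. This follows from \eqref{indep} with $\xi=\delta_{v_0}$.

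Thus the rank is $g+1$ everywhere on $\C^m\times\tilde{W}$. Proposition \ref{fixed fiber} (ii) with $k=1$ completes the proof.\qed

\section{The types with $d_g\ge3$}\label{sec bir}
We study the components of the fiber product of $\phi_L$ with itself, as in \cite[Proposition 6]{DHS}. Here Proposition \ref{no divisor} allows us to apply the purity theorem of Zariski and Nagata \cite[X, 3.1]{SGA1}. It states that a finite surjective morphism from a normal variety to a smooth variety is \'etale if it is \'etale outside codimension two.

\begin{prop}\label{birational}
Let $d_g\ge3$ and $\chi\ge g+2$. If a general polarization of type $D$ is base point free, then $\phi_L$ is birational onto its image for general $\Omega$.
\end{prop}
\begin{proof}
Take a very general $\Omega$ with $\Bs_\Omega=\emptyset$ and $\dim\Ram_\Omega\le g-2$. Suppose that the finite morphism $\phi_L$ has degree larger than $1$ onto its image. Then $\{(p,q);\,\phi_L(p)=\phi_L(q)\}$ has an irreducible component $Z$ of dimension $g$ other than the diagonal. Let $\tilde{Z}$ be its normalization. The projections $p_1,p_2\colon\tilde{Z}\to X_\Omega$ are finite and surjective.

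Let $(p,q)\in Z$ with $p,q\notin\Ram_\Omega$. Then $\phi_L$ embeds neighborhoods of $p$ and $q$ as $g$-dimensional submanifolds. Their intersection has dimension $g$ at $\phi_L(p)$, hence the two germs coincide. So $Z$ is the graph of a biholomorphism near $(p,q)$. This shows that $p_1$ is \'etale outside $p_1^{-1}(\Ram_\Omega)\cup p_2^{-1}(\Ram_\Omega)$, which has codimension at least two. By the purity, $p_1$ is \'etale.

Consequently, $\tilde{Z}$ is the quotient of $\C^g$ by a sublattice of finite index, and $p_1$ is induced by the identity. Since ${\rm End}(X_\Omega)=\Z$, the map $p_2$ is induced by $z\mapsto\lambda z+e$ for some $\lambda\in\Q$ and $e\in\C^g$. From $p_1^*L\cong p_2^*L$ we get $\lambda^2=1$. Hence $\rho(z):=\lambda z+e$ is an automorphism of $X_\Omega$ with $\rho\neq{\rm id}$ and $\phi_L\circ\rho=\phi_L$.

Let $\Gamma$ be the group of the automorphisms of the variety $X_\Omega$ preserving $\phi_L$. A translation in $\Gamma$ belongs to $K(L)$ and acts trivially on $\bP^{\chi-1}$, so it is the identity by (F3). Therefore $\lambda=-1$. Since $\phi_L$ is equivariant, $K(L)$ normalizes $\Gamma$. Hence $t_{2\kappa}=t_\kappa\rho t_\kappa^{-1}\rho^{-1}\in\Gamma$ for every $\kappa\in K(L)$. It follows that $2K(L)=0$, which contradicts $d_g\ge3$. Now (F1) gives the assertion.
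\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2} for $d_g\ge3$]
If $\chi\le g$, then $\chi$ ample divisors have a common point, so $|L|$ has base points. If $\chi\le g+1$, then $\phi_L$ is not birational onto its image, since $X_\Omega$ is not rational.

To show the converse, fix the matrix $D'$ of the $m$ entries larger than $1$, and consider the types $I_n\oplus D'$. They all have the same $\chi$. For $n=0$, a product of elliptic curves is base point free. Suppose that a general polarization of type $I_n\oplus D'$ is base point free and that $\chi\ge m+n+2$. Then $\phi_L$ is birational for general $\Omega$ by Proposition \ref{birational}. Hence a general polarization of type $I_{n+1}\oplus D'$ is base point free by Proposition \ref{step up}. By the induction on $n$, we obtain base point freeness whenever $\chi\ge m+n+1$, and birationality whenever $\chi\ge m+n+2$. The last claim of Theorem \ref{main2} is Proposition \ref{no divisor}.
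\end{proof}

\begin{proof}[Proof of Theorem \ref{main3} for $d_g\ge3$]
Let $\chi\le g$. The base locus is nonempty and is defined by $\chi$ equations, so all of its components have dimension at least $g-\chi$. We have $\chi-1\ge m$, and by Theorem \ref{main1} there is a base point free polarized abelian variety $X_1$ of type $I_{\chi-1-m}\oplus D'$ and dimension $\chi-1$. Let $X_2$ be principally polarized of dimension $g-\chi+1$, and let $p\in X_2$ be outside the theta divisor. The product $X_1\times X_2$ has type $D$, and its base locus is disjoint from $X_1\times\{p\}$. Lemma \ref{cycle} with $k=\chi-1$ gives $\dim\Bs_\Omega\le g-\chi$ for general $\Omega$.
\end{proof}

\section{The types with $d_g\le2$}\label{sec two}
In this section $D$ has $b$ entries equal to $2$ and its other entries are $1$, so that $\chi=2^b$. Every class $c\in\Z^g/D\Z^g$ satisfies $c=-c$, hence all $\theta_c$ are even. Therefore $\phi_L$ is never birational, and the proof of Theorem \ref{main2} is complete.

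Suppose $d_1=1$, and let $e_1$ be the first unit vector. The involution $v\mapsto e_1-v$ preserves every class $c$. At $x=u=e_1/2$ it preserves $(v-x)\cdot\Omega(v-x)$ and changes the sign of $\ee(v\cdot u)=(-1)^{v_1}$. So all $\theta_c$ vanish at this point, and $\Bs_\Omega\neq\emptyset$ for every $\Omega$. If $d_1=2$, then $\chi=2^g\ge g+1$ and a product of elliptic curves is base point free. This completes the proof of Theorem \ref{main1}.

The lower bound in Theorem \ref{main3} holds as before, so it remains to show the following.

\begin{prop}
If $d_g\le2$, then $\dim\Bs_\Omega\le\max\{g-\chi,0\}$ for general $\Omega$.
\end{prop}
\begin{proof}
We use the induction on $b$. The assertion is clear if $b=0$ or $g=1$. Otherwise write $D=(2)\oplus D''$, and apply Section \ref{sec conv} with $m=1$, $n=g-1$ and $S=\{0,1\}$. By the induction hypothesis we can take $\Omega''$ whose base locus $B\subset X''$ satisfies $\dim B\le\max\{n-\chi/2,0\}$.

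The zeros of the limit map $F=(\Theta''(z),\ee(w)\Theta''(z+a))$ are the points lying over $B\cap(B-a)$. This set is a fiber of the difference map $B\times B\to X''$. Hence, for general $a$, it is empty or has dimension at most $2\dim B-n$. Put $k:=\min\{\chi,g\}-1$. If $\chi<g$, then $B\cap(B-a)$ has dimension at most $n-\chi=n-k-1$, and if $\chi\ge g$ it is empty. In both cases a general complete intersection $W\subset X''$ of dimension $k$ is smooth and disjoint from it, where $W=X''$ if $k=n$. By Proposition \ref{fixed fiber} (i), we obtain $\dim\Bs_\Omega\le g-k-1=\max\{g-\chi,0\}$.
\end{proof}

\begin{rem}
\normalfont
For a type with $\chi=g+1$, it was observed in \cite[Section 2]{DHS} that the polarized abelian varieties with a base point form either a divisor in the moduli space or the whole space. Theorem \ref{main1} decides this alternative. The second case occurs exactly when $g=2^b-1$ with $b\ge2$ and the type is $(1,\ldots,1,2,\ldots,2)$.
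\end{rem}

\begin{thebibliography}{99}

\bibitem{BMN}
T.~Baier, J.~M. Mour\~ao, and J.~P. Nunes.
Quantization of abelian varieties: distributional sections and the transition from K\"ahler to real polarizations.
{\em J. Funct. Anal.}, 258:3388--3412, 2010.

\bibitem{BL}
C.~Birkenhake and H.~Lange.
{\em Complex abelian varieties}.
Springer, second edition, 2004.

\bibitem{BLR}
C.~Birkenhake, H.~Lange, and S.~Ramanan.
Primitive line bundles on abelian threefolds.
{\em Manuscripta Math.}, 81:299--310, 1993.

\bibitem{DHS}
O.~Debarre, K.~Hulek, and J.~Spandaw.
Very ample linear systems on abelian varieties.
{\em Math. Ann.}, 300:181--202, 1994.

\bibitem{SGA1}
A.~Grothendieck.
{\em Rev\^etements \'etales et groupe fondamental (SGA 1)}.
Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Hattori}
K.~Hattori.
The geometric quantizations and the measured Gromov-Hausdorff convergences.
{\em arXiv preprint}, 2019.

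\bibitem{HT}
J.-M. Hwang and W.-K. To.
Buser-Sarnak invariant and projective normality of abelian varieties.
In {\em Complex and differential geometry}, Springer, 2011. arXiv:1003.0742.

\bibitem{Ito}
A.~Ito.
Projective normality and basepoint-freeness thresholds of general polarized abelian varieties.
{\em Bull. Lond. Math. Soc.}, 55, 2023.

\bibitem{Iyer}
J.~N. Iyer.
Projective normality of abelian varieties.
arXiv:math/0101067.

\bibitem{Jiang}
Z.~Jiang.
Cohomological rank functions and syzygies of abelian varieties.
arXiv:2010.10053.

\bibitem{Mattuck}
A.~Mattuck.
Cycles on abelian varieties.
{\em Proc. Amer. Math. Soc.}, 9:88--98, 1958.

\bibitem{Mumford}
D.~Mumford.
On the Kodaira dimension of the Siegel modular variety.
In {\em Algebraic geometry -- open problems}, Lecture Notes in Math. 997, pages 348--375, Springer, 1983.

\bibitem{NR}
D.~S. Nagaraj and S.~Ramanan.
Polarisations of type $(1,2,\ldots,2)$ on abelian varieties.
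{\em Duke Math. J.}, 80:157--194, 1995.

\bibitem{Ohbuchi}
A.~Ohbuchi.
Some remarks on ample line bundles on abelian varieties.
{\em Manuscripta Math.}, 57:225--238, 1987.

\end{thebibliography}

\end{document}
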